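\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Asymptotic stability and peakon resolution]{Asymptotic stability and peakon resolution for the Novikov equation without a sign condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Novikov equation is a cubic integrable equation of Camassa-Holm type whose solitary waves are peakons. Their asymptotic stability is known under small perturbations with non-negative momentum density. We prove it in the whole energy space $H^1\cap W^{1,4}$, with no sign condition, with convergence of the phase, and under a sharp inequality between the two conserved energies. This follows from a resolution theorem for arbitrary data: on every region $x>\beta t$ with $\beta>0$, the conservative solution splits into finitely many peakons and peakon clusters, whose speeds are the real parts of the eigenvalues of a Hilbert-Schmidt operator. For a large class of data, containing $H^{5/4}$, these waves carry all the energy. In particular, every solution with finite non-negative momentum converges in $H^1(\R)$ to a train of freely moving peakons.
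\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
We study the long-time behavior of real solutions of
\begin{equation}\label{nov}
u_t-u_{txx}+4u^2u_x=3uu_xu_{xx}+u^2u_{xxx}.
\end{equation}
Novikov \cite{No} found this cubic relative of the Camassa-Holm (CH) equation, and Hone and Wang \cite{HW} gave it a matrix Lax pair. Smooth solutions conserve
\[
E(u)=\int (u^2+u_x^2)\,dx\quad\hbox{and}\quad F(u)=\int\Big(u^4+2u^2u_x^2-\frac13u_x^4\Big)dx,
\]
and the flow preserves the sign of the momentum density $y=u-u_{xx}$. The solitary waves are the peakons and antipeakons
\[
\pm\varphi_c(x-ct),\qquad \varphi_c=\sqrt c\,\varphi,\qquad \varphi(x)=e^{-|x|},\qquad c>0.
\]
Hone, Lundmark and Szmigielski \cite{HLS} computed the solutions made of finitely many peakons, which eventually separate. Kardell and Lundmark observed that peakons and antipeakons can instead travel together in oscillating clusters (see \cite{LS}).

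Orbital stability of $\varphi_c$ was proved in \cite{LLQ} for $y\geq0$, and in \cite{Pa2,CP} without this assumption. Asymptotic stability was proved by Palacios \cite{Pa} and by Chen, Lian, Wang and Xu \cite{CLWX}, following Molinet's work on CH \cite{Mo}. It was extended in \cite{Pa2} to neighborhoods of positive multi-peakons. All these asymptotic results require $y\geq 0$ and a small perturbation. Without the sign condition one has to go past wave breaking: Liu, Luo and Yin \cite{LLY} showed that a strong solution breaks whenever its momentum changes sign. For CH, Molinet \cite{Mo2} treated perturbations whose negative momentum lies to the left of the positive momentum, and Eckhardt and Teschl \cite{ET1,ET2} obtained a splitting into peakons from the self-adjoint spectral problem of that equation. The spectral problem of \eqref{nov} is not self-adjoint.

\subsection{Initial data space}
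The energy space is $X=H^1(\R)\cap W^{1,4}(\R)$, with norm $\|v\|_{H^1}+\|v'\|_{L^4}$. Every $u_0\in X$ generates a unique global conservative solution \cite{CCL}, and this is what we mean by \emph{solution}. We also use
\[
X_0=\Big\{v\in H^1:\ \sum_{j\in\mathbb Z}\|v'\|_{L^4(j,j+1)}^2<\infty\Big\},\qquad X_+=\{v\in H^1:\ v-v''\geq0\},
\]
and the class $Y_+$ of \cite{Pa}, formed by the $v\in X_+$ for which the measure $v-v''$ is finite. Since $|v'|\leq v$ on $X_+$, we have $Y_+\subset X_+\subset X_0\subset X$. By Sobolev's embedding, $H^{5/4}\subset X_0$. Let $\mathcal P_n$ be the set of functions $\sum_{i=1}^n m_i\varphi(\cdot-x_i)$ with $m_i,x_i\in\R$.

For $v\in H^1$ put $w_v=(v+v')/\sqrt2$. The map $v\mapsto w_v$ is a bijection from $H^1$ onto $L^2$, and $\|w_v\|_{L^2}^2=E(v)/2$. For $v\in X$, let $\mathcal A_v$ be the Hilbert-Schmidt operator on $L^2(\R)$ with kernel
\[
\mathcal A_v(x,x')=\begin{cases}e^{x-x'}w_v(x')^2,&x<x',\\ 2w_v(x)w_v(x')-e^{x'-x}w_v(x)^2,&x>x'.\end{cases}
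\]
We denote by $\lambda_j$ the non-zero eigenvalues of $\mathcal A_{u_0}$, repeated according to algebraic multiplicity. Let $c_1>c_2>\cdots$ be the distinct positive values of $\re\lambda_j$, and let $n_k$ be the number of $j$ with $\re\lambda_j=c_k$.

\subsection{Main results}
Our first theorem removes the sign condition from \cite[Theorem 1.2]{Pa}.

\begin{thm}\label{T1}
Let $u_0\in X$, and assume that $E=E(u_0)$ and $F=F(u_0)$ satisfy $6F>E^2$. Put $c_\pm=\frac14\big(E\pm\sqrt{6F-E^2}\big)$. There exist $c^*\in[c_+,E/2]$, $x^*\in\R$ and $\varsigma\in\{\pm1\}$ such that for every $\beta>c_-$
\begin{equation}\label{conv}
\lim_{t\to+\infty}\|u(t)-\varsigma\varphi_{c^*}(\cdot-c^*t-x^*)\|_{H^1(\beta t,+\infty)}=0.
\end{equation}
If $u_0\in X_0$, the convergence also holds in $H^1(-\infty,z)$ for every $z\in\R$.

In particular, there are universal constants $\varepsilon^\star,C>0$ such that, if $0<\beta<c$ and
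\[
\delta:=\|u_0-\varphi_c\|_X\leq\varepsilon^\star\sqrt\beta,
\]
then \eqref{conv} holds with $\varsigma=1$ and $|c^*-c|\leq C\sqrt c\,\delta$. If $u_0\in X_+$, one may take $\delta=\|u_0-\varphi_c\|_{H^1}$.
\end{thm}

It is a consequence of the following description of all solutions.

\begin{thm}\label{T2}
Let $u_0\in X$. There exist functions $\Phi_k(t)\in\mathcal P_{n_k}$ such that, as $t\to+\infty$:
\begin{enumerate}
\item $E(\Phi_k(t))\to2n_kc_k$, and $\|\Phi_k(t)\|_{H^1(|x-c_kt|>\delta t)}\to0$ for every $\delta>0$. If $n_k=1$, then $\Phi_k(t)=\varsigma_k\varphi_{c_k}(\cdot-c_kt-x_k)$ with constants $\varsigma_k\in\{\pm1\}$ and $x_k\in\R$.
\item For every $\beta>0$, $\|u(t)-\sum_{c_k\geq\beta}\Phi_k(t)\|_{H^1(\beta t,+\infty)}\to0$.
\item For every $K$, $\|u(t)-\sum_{k\leq K}\Phi_k(t)\|_{H^1(\R)}^2\to E(u_0)-2\sum_{k\leq K}n_kc_k$.
\end{enumerate}
If $u_0\in X_0$, there is no radiation: $2\sum_kn_kc_k=E(u_0)$.
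\end{thm}

For non-negative momentum there are no clusters, whatever the size of the data.

\begin{thm}\label{T3}
Let $u_0\in X_+$. Then all $\lambda_j$ are positive and simple, and all $\varsigma_k$ equal $1$. The number of peakons is the cardinality of $\supp y_0$ if this set is finite, and is infinite otherwise. If $u_0\in Y_+$, then $\sum_k\sqrt{c_k}<\infty$ and
\[
\lim_{t\to+\infty}\Big\|u(t)-\sum_k\varphi_{c_k}(\cdot-c_kt-x_k)\Big\|_{H^1(\R)}=0.
\]
Moreover, the total masses satisfy $\sup_{t\geq0}\|y(t)\|_{\mathcal M}\leq C\|y_0\|_{\mathcal M}$ with $C$ universal.
\end{thm}

The last bound rules out the growth of the momentum, a possibility left open in \cite{Pa}.

\begin{rem}[Sharpness]
For $u_0=m_1\varphi(\cdot+d)+m_2\varphi$ with $d>0$, formulas \eqref{det} and \eqref{Mv} below show that the eigenvalues are the roots of
\[
\lambda^2-(m_1^2+m_2^2+2m_1m_2e^{-d})\lambda+m_1^2m_2^2(1-e^{-2d}).
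\]
By \eqref{M12}, these roots are $c_\pm$. Theorem \ref{T2} then gives the following.

(a) The ranges $c^*\geq c_+$ and $\beta>c_-$ are optimal. So is the condition $6F>E^2$: when it fails for these data, $n_1=2$ and the leading wave has twice the energy of a peakon of the same speed.

(b) The power $\sqrt\beta$, which replaces $\beta^8$ in \cite{Pa}, is optimal. It suffices to add a distant peakon of speed $2\beta$.

(c) Without the sign condition, smallness in $H^1$ is not enough. The data $\varphi_c+\sqrt{c/3}\,d^{-1/4}(\varphi-\varphi(\cdot+d))$ tend to $\varphi_c$ in $H^1$ as $d\to0$, but they split into two waves whose speeds tend to $c/3$ and $2c/3$.
\end{rem}

\begin{rem}
Two questions remain open. When $n_k\geq2$, we do not prove that $\Phi_k$ can be chosen to be an exact solution. For $u_0\in X\setminus X_0$, we do not know whether $E(u_0)-2\sum_k n_kc_k$ can be positive.
\end{rem}

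The work closest to ours in method is \cite{LLY}. For strong solutions in $H^s$, $s>5/2$, its authors construct an isometry that conjugates a compact Lax operator at different times. They prove a completeness property of its root vectors, which for such data amounts to the last identity of Theorem \ref{T2}. They deduce that, for global solutions, the energy to the left of suitable characteristics decays. Proposition \ref{lax} is a version of their Lemma 2.7 valid past wave breaking, and Step 3 of Proposition \ref{loc} uses the surjectivity mechanism of their Proposition 3.1. The factorization in Proposition \ref{lax} is the analogue of Symes's for the Toda lattice \cite{Sy}. The idea of comparing the exponential growth of norming constants along rays comes from \cite{ET1,ET2}.

\subsection{Organization of this paper}
Section \ref{s2} sets up the determinants and the Lax equation for conservative solutions. Section \ref{s3} proves a rigidity inequality and locates the spectral subspaces in space. Theorem \ref{T2} is proved in Section \ref{s4}, and Theorems \ref{T1} and \ref{T3} in Section \ref{s5}. Three technical lemmas are proved in the appendix.

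\section{Preliminaries}\label{s2}

\subsection{Preliminaries and definitions}
We write $\|\cdot\|$ for the norm of the complex space $L^2(\R)$ and for the operator norm. Operators are identified with their kernels, and $(f\otimes g)(\xi,\eta)=f(\xi)g(\eta)$. A pair $(a,b)$ of real functions is \emph{admissible} if $w=ab\in L^2$ and the kernel $G$ below is square integrable:
\begin{gather*}
G=\one_{\xi<\eta}\,a(\xi)^2b(\eta)^2,\qquad B=2\,\one_{\eta<\xi}\,w(\xi)w(\eta),\qquad T=\one_{\eta<\xi}\big(a(\xi)b(\eta)-b(\xi)a(\eta)\big)^2,\\
A=G-G^*+B=a^2\otimes b^2-T.
\end{gather*}
The operator $A$ is real and Hilbert-Schmidt, and $A+A^*=2w\otimes w$. Hence its eigenvalues have non-negative real parts, and $\ker A=\ker A^*$ is orthogonal to $w$. Moreover, for every orthogonal projection $P$ of finite rank,
\begin{equation}\label{trP}
\|Pw\|^2=\re\tr PAP.
\end{equation}
Set $M_0=1$ and
\[
M_n=\int_{\xi_1<\dots<\xi_n}a(\xi_1)^2\,T(\xi_2,\xi_1)\cdots T(\xi_n,\xi_{n-1})\,b(\xi_n)^2\,d\xi_1\cdots d\xi_n\geq0.
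\]

\begin{lem}
For every admissible pair and every $z\in\C$,
\begin{equation}\label{det}
D(z):=\sum_{n\geq0}(-z)^nM_n=e^{-z\|w\|^2}{\det}_2(1-zA).
\end{equation}
\end{lem}

Here ${\det}_2(1-zA)=\prod(1-z\lambda)e^{z\lambda}$, the product running over the eigenvalues. It is continuous in the Hilbert-Schmidt norm, locally uniformly in $z$ \cite[Chapter 9]{Si}.

\begin{proof}
If $L$ is a strictly lower triangular $n\times n$ matrix, then $\det(fg^T-L)=g^TL^{n-1}f$. So the integrand of $M_n$ is $\det(A(\xi_i,\xi_j))$, with $A(\xi,\xi)=w(\xi)^2$. Expanding these minors over permutations and grouping by cycles gives $D(z)=\exp(-z\|w\|^2-\sum_{n\geq2}z^n\tr A^n/n)$ as formal series. This is the Taylor series of the right-hand side of \eqref{det}.
\end{proof}

For an interval $I$ we write $A_I=\one_IA\one_I$, $M_{n,I}$ and $D_I$ for the objects attached to $(a\one_I,b\one_I)$. The indices $<\xi$ and $>\xi$ stand for half-lines.

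For $v\in X$, the pair $(e^{x/2},e^{-x/2}w_v)$ is admissible and its operator is $\mathcal A_v$. With $\theta=e^{-x}w_v$ and the convention $\theta(x_{n+1})=0$, its coefficients are
\begin{equation}\label{Mv}
M_n(v)=\int_{x_1<\dots<x_n}\prod_{i=1}^ne^{2x_i}\big(\theta(x_i)-\theta(x_{i+1})\big)^2dx_1\cdots dx_n.
\end{equation}
Since $\int_{-\infty}^{x'}e^{x-x'}w_v(x)dx=v(x')/\sqrt2$, we also find
\begin{equation}\label{M12}
\tr\mathcal A_v^2=\int(2\sqrt2\,vw_v^3-w_v^4)=\frac34F(v),\qquad M_1(v)=\frac{E(v)}2,\qquad M_2(v)=\frac{E(v)^2-3F(v)}8.
\end{equation}

\subsection{Well-posedness}
Let $p=\frac12e^{-|x|}$, $N_1=p*(u^3+\frac32uu_x^2)$ and $N_2=\frac12p*u_x^3$. Equation \eqref{nov} reads $u_t+u^2u_x+\partial_xN_1+N_2=0$. A weak solution is \emph{conservative} if $u_x^4\,dx$, completed by a singular measure, obeys the same balance law as for smooth solutions; see \cite[Definition 1.1]{CCL}.

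\begin{thm}[{\cite[Theorem 1.1 and Section 4]{CCL}}]\label{gwp}
Every $u_0\in X$ generates a unique conservative solution on $[0,\infty)$. The energy $E$ is conserved, and convergence of the data in $X$ implies locally uniform convergence of the solutions. Moreover $u(t,q(t,\xi))=U(t,\xi)$, where $q(t,\cdot)$ is a continuous non-decreasing surjection of $\R$, and
\begin{gather*}
q_\xi=r^4,\qquad U_\xi=r^3s,\qquad q_t=U^2,\qquad U_t=-\partial_xN_1-N_2,\\
r_t=\tfrac12Us,\qquad s_t=r(U^3-N_1-\partial_xN_2).
\end{gather*}
The terms $N_i$ and $\partial_xN_i$ are evaluated at $x=q$. The functions $U,r,s$ are $C^1$ in time with values in $H^1$, $L^\infty$ and $L^2\cap L^\infty$ respectively, and $r(0,\cdot)>0$.
\end{thm}

Our label $\xi$ is the variable $Y$ of \cite{CCL}. In the notation of that paper, our unknowns are $r=\xi^{1/4}\cos\frac v2$ and $s=\xi^{1/4}\sin\frac v2$.

Data in $X_+$ are limits in $X$ of smooth data in $Y_+$, obtained by truncating and mollifying $y_0$. The corresponding solutions are smooth and global, with $y\geq0$ \cite{WY}. Hence $X_+$ is invariant. For $u_0\in Y_+$ our solution is the one used in \cite{Pa}, since both are limits of the solutions with mollified data.

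\subsection{The Lax equation}
From now on $u_0\in X\setminus\{0\}$ is fixed, and
\[
\sigma=\frac{Ur+s}{\sqrt2},\qquad a=e^{q/2}r,\qquad b=e^{-q/2}\sigma.
\]
Then $\int_{-\infty}^\xi a^4=\frac12e^{2q}$, $w=r\sigma$ and $\|G\|_\HS^2=\frac12\int\sigma^4$, so $(a,b)$ is admissible at each time. The index $0$ denotes values at $t=0$.

The map $h\mapsto r^2h(q)$ is an isometry from $L^2(dx)$ into $L^2(d\xi)$. It sends $w_{u(t)}$ to $w$, and it sends $w_{\varphi(\cdot-x)}$ to $\sqrt2e^{-x}a^2\one_{q<x}$. At $t=0$ it is unitary and conjugates $\mathcal A_{u_0}$ to $A_0$.

\begin{lem}
We have
\begin{equation}\label{ab}
\partial_ta=b\int_{-\infty}^\xi a^3b,\qquad \partial_tb=-a\int_\xi^\infty ab^3.
\end{equation}
\end{lem}

\begin{proof}
The first identity follows from $\partial_ta=be^qU/\sqrt2$ and $(e^qU)_\xi=\sqrt2a^3b$. Next,
\[
\sqrt2\,\partial_t\sigma=\tfrac12U^2(Ur+s)+r\big[\tfrac12u^3-(1+\partial_x)(N_1+N_2)\big](q).
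\]
We have $(1+\partial_x)p*f=\int_x^\infty e^{x-x'}f\,dx'$ and $u^3=\int_x^\infty e^{x-x'}(u^3-3u^2u_x)dx'$. So the bracket equals $-\frac12\int_x^\infty e^{x-x'}(u+u_x)^3dx'=-\sqrt2e^q\int_\xi^\infty ab^3$. This gives the second identity.
\end{proof}

We call an operator $R$ \emph{causal} if $\one_{<\xi}R\one_{>\xi}=0$ for all $\xi$. Such an operator acts on functions that are square integrable on every left half-line. Its adjoint acts in the same way on right half-lines.

\begin{prop}\label{lax}
There are real unitary operators $Q=Q(t)$ such that $A=QA_0Q^*$ and $w=Qw_0$. The operator $R=Qe^{tA_0}$ and its inverse are causal, and
\[
a^2=Ra_0^2,\qquad b^2=(R^*)^{-1}b_0^2.
\]
In particular $\|w\|$ and $D$ do not depend on $t$, and $\sup_t\|G\|_\HS<\infty$.
\end{prop}

\begin{proof}
The kernel $G$ is pointwise continuous in $t$, and so is its norm. Hence $G$, $B$ and $A$ are continuous in the Hilbert-Schmidt norm. Let $K=B-A=G^*-G$. By \eqref{ab},
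\[
\partial_ta^2=Ba^2,\qquad\partial_tb^2=-B^*b^2,\qquad\partial_tw=Kw.
\]
For $\xi<\eta$ we have $(BA)(\xi,\eta)=(Ba^2)(\xi)b(\eta)^2$ and $(AB)(\xi,\eta)=a(\xi)^2(B^*b^2)(\eta)$. Thus $\partial_tA=[B,A]=[K,A]$ above the diagonal. Both sides have the same symmetric part $[K,w\otimes w]$, so the identity holds everywhere.

Let $\partial_tQ=KQ$ with $Q(0)=1$. Then $Q$ is unitary, $Q^*AQ$ and $Q^*w$ are constant, and $\partial_tR=BR$. Since $B$ is causal, the statements on $R$ follow. Finally, $\sqrt2\|G\|_\HS=\|K\|_\HS\leq\|A_0\|_\HS+\sqrt2\|w_0\|^2$.
\end{proof}

For an interval $J$, define $u_J(t)\in X$ by $w_{u_J}=w_{u(t)}\one_J$. This function vanishes to the left of $J$ and is a multiple of $e^{-x}$ to its right. Let $I$ be an interval of labels that $q$ maps onto $J$, up to endpoints. Keeping only the labels with $r\neq0$ in the non-negative integral $M_n$, we get
\begin{equation}\label{EL}
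M_n(u_J(t))\leq M_n[a,b\one_I].
\end{equation}
In particular $M_n(u(t))\leq M_n(u_0)$.

\section{Rigidity and localization of the spectral subspaces}\label{s3}

\subsection{Comments on the method of proof}
We show that $Q(t)$ carries the spectral subspace $\{\re\lambda>\beta\}$ of $A_0$ to the region $x>\beta t$, and its orthogonal complement in $\overline{\ran A_0}$ to the region $x<\beta t$. Near the ray $x=c_kt$ the operator $A$ is then almost of rank $n_k$, so the local coefficient $M_{n_k+1}$ tends to zero. A rigidity inequality turns this into closeness to $\mathcal P_{n_k}$.

\subsection{A rigidity inequality}

\begin{prop}\label{rig}
For $v\in X$ and $n\geq0$,
\[
\operatorname{dist}_{H^1}(v,\mathcal P_n)^2\leq2(n+1)M_{n+1}(v)^{1/(n+1)}.
\]
Moreover, if $M_{n+1,>x_*}(v)=0$, then on $(x_*,\infty)$ the function $\theta=e^{-x}w_v$ is a step function with at most $n$ jumps, vanishing near $+\infty$.
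\end{prop}

\begin{proof}
The elements of $\mathcal P_n$ are exactly the functions for which $\theta$ is a step function with at most $n$ jumps, vanishing near $+\infty$. Let $\eta>M_{n+1}(v)^{1/(n+1)}$, and put $\operatorname{osc}(J)=\min_{\kappa\in\R}\int_Je^{2x}(\theta-\kappa)^2$. Define
\[
z_1=\inf\Big\{z:\int_z^\infty e^{2x}\theta^2\leq\eta\Big\},\qquad z_{i+1}=\inf\{z<z_i:\ \operatorname{osc}(z,z_i)\leq\eta\},
\]
as long as $z_i>-\infty$. If $z_{n+1}>-\infty$, equality holds on each of the $n+1$ intervals so obtained. Place one variable of \eqref{Mv} in each interval and integrate from left to right. This gives $M_{n+1}(v)\geq\eta^{n+1}$, a contradiction.

Hence at most $n+1$ such intervals cover $\R$. Take the value $0$ on $(z_1,\infty)$ and the minimizing constant on the other intervals. The resulting $\Phi\in\mathcal P_n$ satisfies $\|w_v-w_\Phi\|^2\leq(n+1)\eta$, which proves the inequality.

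On a half-line where $M_{n+1}$ vanishes, the same argument applies with every $\eta>0$. So $\theta$ is there an $L^2_{loc}$ limit of step functions with at most $n$ jumps, and is therefore one of them. Its last value is $0$ because $e^x\theta\in L^2$.
\end{proof}

\subsection{Description of the spectral subspaces}
Set
\[
\alpha=\int_{-\infty}^\xi a^4,\qquad\omega=a^2+\alpha b^2,\qquad\tilde\alpha=\int_\xi^\infty b^4,\qquad\tilde\omega=b^2+\tilde\alpha a^2.
\]
We have $\int\alpha b^4=\int\tilde\alpha a^4=\|G\|_\HS^2$ and $\alpha\tilde\alpha\leq\|G\|_\HS^2$. Therefore, with $C$ independent of $t$,
\begin{equation}\label{om}
\|\one_{<\xi}\,\omega\|\leq Ce^{q(t,\xi)},\qquad\|\one_{>\xi}\,\tilde\omega\|\leq Ce^{-q(t,\xi)}.
\end{equation}

\begin{lem}\label{volt}
For every $\rho>0$ there is $C$, independent of $t$, such that $\sum_n\rho^nT^n\omega\leq C\omega$ and $\sum_n\rho^nT^{*n}\tilde\omega\leq C\tilde\omega$.
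\end{lem}

\begin{proof}
See the appendix, Section \ref{a1}.
\end{proof}

Let $\mathcal W$ be the Banach space of functions with $|h|\leq C\omega$, and define $\tilde{\mathcal W}$ likewise. If $\phi$ is holomorphic near $0$, the lemma defines $\phi(T)$ on $\mathcal W$ and $\phi(T^*)$ on $\tilde{\mathcal W}$ by power series, with bounds uniform in time. For $h\in\mathcal W$ we have $b^2h\in L^1$, and
\begin{equation}\label{AT}
Ah=a^2\int_\R b^2h-Th,\qquad A_{<\xi}h=a^2\int_{-\infty}^\xi b^2h-Th\quad\hbox{on }(-\infty,\xi).
\end{equation}
For $\lambda\neq0$ put $f_\lambda=(\lambda+T)^{-1}a^2$ and $g_\lambda=(\lambda+T^*)^{-1}b^2$. Since $M_{n+1,<\xi}=\int_{-\infty}^\xi b^2T^na^2$ and $M_{n+1,>\xi}=\int_\xi^\infty a^2T^{*n}b^2$, we obtain
\begin{align}
(\lambda-A_{<\xi})f_\lambda&=D_{<\xi}(1/\lambda)\,a^2\ \hbox{ on }(-\infty,\xi),& D_{<\xi}(1/\lambda)&=1-\int_{-\infty}^\xi b^2f_\lambda,\label{jf}\\
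(\lambda-A^*_{>\xi})g_\lambda&=D_{>\xi}(1/\lambda)\,b^2\ \hbox{ on }(\xi,\infty),& D_{>\xi}(1/\lambda)&=1-\int_\xi^\infty a^2g_\lambda.\label{jg}
\end{align}

\begin{lem}\label{root}
{\rm(i)} If $\phi$ is holomorphic near $0$, then
\[
R\,\phi(T_0)a_0^2=\phi(T)a^2,\qquad(R^*)^{-1}\phi(T_0^*)b_0^2=\phi(T^*)b^2.
\]
{\rm(ii)} Let $V$ and $\tilde V$ be the spectral subspaces of $A$ and $A^*$ for a finite set of non-zero eigenvalues that is closed under conjugation. Let $N=\dim V$, and let $\chi$ be the characteristic polynomial of $A|_V$. Then
\[
\pi\mapsto\chi(-T)^{-1}\pi(T)a^2\qquad\hbox{and}\qquad\pi\mapsto\chi(-T^*)^{-1}\pi(T^*)b^2
\]
are bijections from the polynomials of degree less than $N$ onto $V$ and $\tilde V$.
\end{lem}

\begin{proof}
(i) Fix $\xi$ and $|\lambda|>\|A_0\|$, and let $f_{\lambda,0}$ denote $f_\lambda$ at $t=0$. We know that $AR=RA_0$, that $R$ is causal, and that the range of $\one_{<\xi}A\one_{>\xi}$ lies in $\C\,a^2\one_{<\xi}$. By \eqref{jf}, $(\lambda-A_{<\xi})Rf_{\lambda,0}$ is then a multiple of $a^2$ on $(-\infty,\xi)$. Hence $Rf_{\lambda,0}=\kappa f_\lambda$ there, for some constant $\kappa$.

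As $\eta\to-\infty$ we have $\|A_{<\eta}\|\to0$ and $D_{<\eta}(1/\lambda)\to1$. So \eqref{jf} gives
\[
\|\one_{<\eta}(\lambda f_\lambda-a^2)\|=o(\|\one_{<\eta}a^2\|)
\]
at time $0$ and at time $t$. Since $R^{\pm1}$ are bounded and causal and $Ra_0^2=a^2$, this forces $\kappa=1$. Expanding in $1/\lambda$ yields $RT_0^na_0^2=T^na^2$ for all $n$, which proves the first identity.

(ii) We claim that $h\in L^2$ and $k=(\lambda-A)h\in\mathcal W$, with $\lambda\neq0$, imply $h\in\mathcal W$. Choose $\xi$ with $\|A_{<\xi}\|<|\lambda|$. On $(-\infty,\xi)$ we have $(\lambda-A_{<\xi})h=k+\kappa a^2$ for some constant $\kappa$. By \eqref{AT} and \eqref{jf}, the unique solution of this equation has the form $(\lambda+T)^{-1}k+\kappa'f_\lambda$. So $|h|\leq C\omega$ on $(-\infty,\xi)$. On $(\xi,\infty)$, the Cauchy-Schwarz inequality gives $|Ah|\leq C(a^2+|w|+\alpha^{1/2}b^2)\leq C\omega$, because $\alpha\geq\alpha(\xi)>0$. This proves the claim, and by induction $V\subset\mathcal W$.

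For $h\in V$, iterating \eqref{AT} gives $0=\chi(A)h=\chi(-T)h-\pi(T)a^2$ with $\deg\pi<N$. Thus the range of the first map contains $V$, and counting dimensions shows that this map is a bijection onto $V$.

The statements on $A^*$ follow by reversing the direction of $\xi$ and exchanging $a$ with $b$. This exchanges $A,T,R$ with $A^*,T^*,(R^*)^{-1}$. If $b$ vanishes near $+\infty$, one replaces $+\infty$ by $\xi_+=\sup\supp b$. This label is independent of $t$ by Proposition \ref{lax}, and every $A^*h$ vanishes beyond it.
\end{proof}

\subsection{Localization}
Let $\mathcal H=\overline{\ran A_0}=\overline{\ran A_0^*}$, which contains $w_0$. For $\beta>0$ different from all $c_k$, let $V_\beta$ be the spectral subspace of $A_0$ for $\{\re\lambda>\beta\}$. It has finite dimension. Let $P_\beta$ be the orthogonal projection onto it. We denote by $\xi_t(x)$ the smallest label with $q(t,\xi)=x$.

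\begin{prop}\label{loc}
For every $h\in\mathcal H$, we have $\|\one_{>\xi_t(\beta t)}Q(t)h-Q(t)P_\beta h\|\to0$ as $t\to+\infty$.
\end{prop}

\begin{proof}
Write $V=V_\beta$, $N=\dim V$ and $\xi(t)=\xi_t(\beta t)$. Let $\Pi$ be the Riesz projection onto $V$ and let $\tilde V=\ran\Pi^*$, so that $\ker\Pi^*=V^\perp$. Choose $0<\beta_-<\beta<\beta_+$ with no $c_k$ in $[\beta_-,\beta_+]$. We must show that $\one_{<\xi(t)}Qh\to0$ for $h\in V$, and that $\one_{>\xi(t)}Qh\to0$ for $h\in\mathcal H\cap V^\perp$.

\medskip
\textbf{Step 1:} Let $h\in V$. By Lemma \ref{root}, $e^{-tA_0}h=\chi(-T_0)^{-1}\pi_t(T_0)a_0^2$, where the coefficients of $\pi_t$ are $O(e^{-\beta_+t})$. Hence $Qh=Re^{-tA_0}h=\chi(-T)^{-1}\pi_t(T)a^2$, and $|Qh|\leq Ce^{-\beta_+t}\omega$. By \eqref{om},
\[
\|\one_{<\xi(t)}Qh\|\leq Ce^{(\beta-\beta_+)t}.
\]

\textbf{Step 2:} Let $h=(1-\Pi^*)k$, with $k\in L^2$ supported in $(-\infty,\xi_0]$. Choose a contour $\Gamma\subset\{\re\lambda\leq\beta_-\}$ that surrounds the spectrum of $A_0^*$ in this half-plane and avoids the spectrum of $(A_0^*)_{>\xi_0}$. Then
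\[
Qh=(R^*)^{-1}e^{tA_0^*}h=\frac1{2\pi i}\oint_\Gamma e^{\lambda t}(R^*)^{-1}(\lambda-A_0^*)^{-1}k\,d\lambda.
\]
On $(\xi_0,\infty)$, the operator $\lambda-(A_0^*)_{>\xi_0}$ maps $(\lambda-A_0^*)^{-1}k$ to a multiple of $b_0^2$. By \eqref{jg}, $(\lambda-A_0^*)^{-1}k=\kappa(\lambda)g_{\lambda,0}$ there, with $\kappa$ bounded on $\Gamma$. Lemmas \ref{volt} and \ref{root}(i) give $|Qh|\leq Ce^{\beta_-t}\tilde\omega$ on $(\xi_0,\infty)$. So, whenever $\xi(t)\geq\xi_0$,
\[
\|\one_{>\xi(t)}Qh\|\leq Ce^{(\beta_--\beta)t}.
\]

\textbf{Step 3:} Let $\xi_*\in(-\infty,+\infty]$ be the supremum of the $\xi$ such that no non-zero element of $\tilde V$ vanishes on $(\xi,\infty)$. Let $\xi_0<\xi_*$. By duality, $\Pi L^2(\xi_0,\infty)=V$. So there is $k\in\ker\Pi$ equal to $a_0^2$ on $(-\infty,\xi_0)$. Then $Rk=a^2$ on this half-line, and
\[
2^{-1/2}e^{q(t,\xi_0)}\leq\|Rk\|=\|e^{tA_0}k\|\leq Ce^{\beta_-t}.
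\]
Therefore $\xi(t)>\xi_0$ for large $t$. By Step 2 and density, $\one_{>\xi(t)}Qh\to0$ for all $h\in(1-\Pi^*)L^2(-\infty,\xi_*)$.

\medskip
\textbf{Step 4:} It remains to see that this space contains $\mathcal H\cap V^\perp$. This is clear if $\xi_*=+\infty$, so assume $\xi_*<\infty$ and work at $t=0$. Since $\tilde V$ has finite dimension, its restriction to $J=(\xi_*,\infty)$ has dimension $d<N$. By Lemma \ref{root}(ii), $\chi(-T^*)^{-1}\pi(T^*)b^2=0$ on $J$ for some $\pi\neq0$ of degree at most $d$. The function $\phi(z)=z^d\chi(-z)/\pi(z)$ is holomorphic near $0$, and $\phi(T^*)$ preserves the property of vanishing on $J$. Thus $T^{*d}b^2=0$ on $J$, and $M_{d+1,J}=0$.

By Proposition \ref{rig}, $\theta=b/a$ is on $J$ a step function with at most $d$ jumps, vanishing near $+\infty$. Now
\[
A(\xi,\eta)=a(\xi)^2a(\eta)^2\big(\theta(\eta)^2-\one_{\eta<\xi}(\theta(\xi)-\theta(\eta))^2\big).
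\]
For each $\xi$, the last factor is constant in $\eta$ on each step of $\theta$ in $J$, and is zero on the last one. So the restriction of $\mathcal H=\overline{\ran A_0^*}$ to $J$ has dimension at most $d$. It therefore coincides with the restriction of its subspace $\tilde V$. Hence every $h\in\mathcal H\cap V^\perp$ can be written $g+k$ with $g\in\tilde V$ and $k\in L^2(-\infty,\xi_*)$, and then $h=(1-\Pi^*)h=(1-\Pi^*)k$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{s4}

Choose $\beta_0>c_1>\beta_1>c_2>\beta_2>\cdots$, all positive. If there is no $c_k$, take any $\beta_0>0$. Put
\[
J_k=(\beta_kt,\beta_{k-1}t),\qquad I_k=(\xi_t(\beta_kt),\xi_t(\beta_{k-1}t)),\qquad P^k=P_{\beta_k}-P_{\beta_{k-1}}.
\]
On the range of $P^k$, the operator $P^kA_0P^k$ has as eigenvalues the $n_k$ numbers $\lambda_j$ with real part $c_k$. Their sum is $n_kc_k$, since they are symmetric under conjugation.

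We shall use the following standard fact. Suppose that orthogonal projections $P(t)$ and $P'(t)$ converge strongly on $\mathcal H$ to orthogonal projections $P$ and $P'$. Then $P(t)A_0P'(t)\to PA_0P'$ in the Hilbert-Schmidt norm, because the ranges of $A_0$ and $A_0^*$ lie in $\mathcal H$.

\medskip
\textbf{Step 1:} \emph{Construction of $\Phi_k$.} By Proposition \ref{loc}, $Q^*\one_{I_k}Q\to P^k$ strongly on $\mathcal H$. Together with \eqref{trP}, this gives
\begin{equation}\label{wk}
\|w\one_{I_k}-QP^kw_0\|\to0,\qquad\|w\one_{I_k}\|^2\to n_kc_k.
\end{equation}
The operator of the pair $(a,b\one_{I_k})$ is $A_{I_k}+Z-Z^*$, where $Z=\one_{<\xi_t(\beta_kt)}A\one_{I_k}$. In the Hilbert-Schmidt norm,
\[
Q^*A_{I_k}Q\to P^kA_0P^k,\qquad Q^*ZQ\to(1-P_{\beta_k})A_0P^k=0.
\]
By \eqref{det}, the determinant of this pair converges locally uniformly to $\prod_{\re\lambda_j=c_k}(1-z\lambda_j)$, a polynomial of degree $n_k$. So its coefficient $M_{n_k+1}$ tends to $0$. By \eqref{EL} and Proposition \ref{rig}, there is $\Phi_k(t)\in\mathcal P_{n_k}$ with
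\[
\|u_{J_k}(t)-\Phi_k(t)\|_{H^1}\to0.
\]

By \eqref{wk}, $E(\Phi_k)\to2n_kc_k$. Also by \eqref{wk}, moving $\beta_k$ and $\beta_{k-1}$ closer to $c_k$ changes $u_{J_k}$ by $o(1)$ in $H^1$. Since $u_{J_k}$ vanishes to the left of $J_k$ and decays exponentially to its right, the localization in (1) follows.

As $P_{\beta_0}=0$, we have $u_{(\beta_0t,\infty)}\to0$ in $H^1$. Hence
\[
u-\sum_{k\leq K}\Phi_k=u_{(-\infty,\beta_Kt)}+o(1)\quad\hbox{in }H^1(\R).
\]
Taking norms gives (3). For (2), let $K$ be the number of $c_k\geq\beta$ and choose $\beta_K<\beta$. Then $u_{(-\infty,\beta_Kt)}$ is exponentially small in $H^1(\beta t,\infty)$.

\medskip
\textbf{Step 2:} \emph{Convergence of the phase.} Assume $n_k=1$, so that $c=c_k$ is a simple eigenvalue. Let $\mathbf e$ be the real unit vector in the range of $P^k$ with $\langle w_0,\mathbf e\rangle=\sqrt c$. By Step 1 we may take $\Phi_k(t)=\varsigma(t)\varphi_c(\cdot-x(t))$, with $\varsigma(t)=\pm1$ and $x(t)/t\to c$. Put $\xi=\xi_t(x(t))$, which lies in $I_k$ for large $t$. By \eqref{wk},
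\begin{equation}\label{Qe}
\|Q\mathbf e-\varsigma(t)\sqrt2e^{-x(t)}a^2\one_{<\xi}\|\to0.
\end{equation}
In particular $\one_{>\xi}Q\mathbf e\to0$, so $Q^*\one_{>\xi}Q\to P_{\beta_{k-1}}$ strongly on $\mathcal H$. As in Step 1, we deduce
\[
D_{>\xi}(1/c)\to d_k:=\prod_{\re\lambda_j>c}(1-\lambda_j/c)\neq0.
\]

By Lemma \ref{root}, $g_c$ is an eigenvector of $A^*$ for the eigenvalue $c$, and $g_c=e^{-ct}Qg_{c,0}$. Comparing $A^*g_c=b^2\int a^2g_c-T^*g_c$ with $(c+T^*)g_c=b^2$ gives $\int_\R a^2g_c=1$. Then \eqref{jg} and \eqref{Qe} yield
\[
D_{>\xi}(1/c)=\int_{-\infty}^\xi a^2g_c=\frac{\varsigma(t)e^{x(t)-ct}}{\sqrt2}\big(\langle\mathbf e,g_{c,0}\rangle+o(1)\big).
\]
The vector $g_{c,0}$ is orthogonal to $V_{\beta_{k-1}}$ but not to $V_{\beta_k}$, so $\langle\mathbf e,g_{c,0}\rangle\neq0$. Therefore
\[
\varsigma(t)e^{x(t)-ct}\to\varsigma_ke^{x_k}:=\frac{\sqrt2\,d_k}{\langle\mathbf e,g_{c,0}\rangle}\neq0,
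\]
and we may replace $\Phi_k(t)$ by $\varsigma_k\varphi_c(\cdot-ct-x_k)$.

\medskip
\textbf{Step 3:} \emph{Absence of radiation.} Let $\gamma=E(u_0)/2-\sum_kn_kc_k$. By (3), $\gamma\geq0$. By \eqref{det}, for $\tau>0$,
\begin{equation}\label{gam}
D(-\tau)=e^{\gamma\tau}\prod_j|1+\tau\lambda_j|\geq e^{\gamma\tau}.
\end{equation}
If $u_0\in X_0$, the next lemma gives $D(-\tau)\leq C_\varepsilon e^{\varepsilon\tau}$ for every $\varepsilon>0$. Hence $\gamma=0$. \qed

\begin{lem}\label{type}
For $v\in X_0$ and $\varepsilon>0$ there is $C_\varepsilon$ such that $M_n(v)\leq C_\varepsilon\varepsilon^n/n!$ for all $n$.
\end{lem}

\begin{proof}
See the appendix, Section \ref{a2}.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T3}}\label{s5}

\subsection{Proof of Theorem \ref{T1}}
\textbf{Step 1:} By Lidskii's theorem and \eqref{M12}, $\sum\lambda_j^2=\frac34F$. Hence
\[
\sum_kn_kc_k^2\geq\frac34F>\frac{E^2}8,\qquad\sum_kn_kc_k\leq\frac E2.
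\]
It follows that $c_1>E/4$ and $n_1=1$. Next, $c_1^2+(E/2-c_1)^2\geq\frac34F$ gives $c_1\geq c_+$. All other speeds are at most $E/2-c_1\leq c_-$. Parts (1) and (2) of Theorem \ref{T2} now give \eqref{conv} with $c^*=c_1$.

If $u_0\in X_0$, parts (1) and (3) give $\limsup_t\|u(t)\|_{H^1(-\infty,z)}^2\leq E-2\sum_{k\leq K}n_kc_k$ for every $K$. The infimum of the right-hand side is $0$.

\medskip
\textbf{Step 2:} Assume $\delta\leq\varepsilon^\star\sqrt\beta$, and write $W=w_{u_0}$ and $W_c=w_{\varphi_c}$. By \eqref{Mv}, $M_2(u_0)^{1/2}$ is the norm in $L^2(\{x<x'\})$ of $W(x)W(x')-e^{x-x'}W(x')^2$. This expression vanishes when $W=W_c$. So
\[
M_2(u_0)^{1/2}\leq\|W\otimes W-W_c\otimes W_c\|_\HS+\|W^2-W_c^2\|\leq C\sqrt c\,\delta.
\]
If $u_0\in X_+$, then $\|W\|_{L^\infty}\leq C\sqrt c$, and the same bound holds with the $H^1$ distance. Also $M_1(u_0)=c+O(\sqrt c\,\delta)$.

By \eqref{M12}, $6F-E^2=4(M_1^2-4M_2)$, and $c_\pm$ are the roots of $\lambda^2-M_1\lambda+M_2$. For small $\varepsilon^\star$ we therefore get $6F>E^2$, $c_-\leq C\delta^2<\beta$ and $|c^*-c|\leq C\sqrt c\,\delta$.

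It remains to find the sign. By \eqref{EL}, Proposition \ref{rig} and the conservation of $E$, each $u(t)$ is within $C\sqrt{\varepsilon^\star c}$ in $H^1$ of a translate of $\varphi_c$ or of $-\varphi_c$. Since $\sup_xu(t,x)$ is continuous in $t$, the first case holds for all times. Thus $\varsigma=1$. \qed

\subsection{Proof of Theorem \ref{T3}}
The assertions on the eigenvalues are contained in the following lemma, whose proof is the classical argument for oscillation kernels \cite{GK}. For multi-peakons the result is due to \cite{HLS}.

\begin{lem}\label{osc}
If $u_0\in X_+$, the $\lambda_j$ are positive and simple. Their number is the cardinality of $\supp y_0$ if this set is finite, and is infinite otherwise.
\end{lem}

\begin{proof}
See the appendix, Section \ref{a3}.
\end{proof}

Thus $n_k=1$ for all $k$, and $u\geq0$ forces $\varsigma_k=1$. Since $\gamma=0$, formula \eqref{gam} reads $D(-\tau)=\prod_k(1+\tau c_k)$. As $\int_0^\infty\log(1+\tau c)\tau^{-3/2}d\tau=2\pi\sqrt c$, we have
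\begin{equation}\label{sq}
2\pi\sum_k\sqrt{c_k}=\int_0^\infty\log D(-\tau)\,\tau^{-3/2}d\tau.
\end{equation}

Let $v\in X_+$, let $y=v-v''$, and let $D_v$ be the determinant of $v$. Since $\theta'=-e^{-x}y/\sqrt2$, the $i$-th factor in \eqref{Mv} is $\frac12\big(\int_{x_i}^{x_{i+1}}e^{x_i-z}dy(z)\big)^2$, with $x_{n+1}=+\infty$. Put $m_j=y([j,j+1))$ and $\tilde m_j=\int_{[j,\infty)}e^{j+1-z}dy(z)$, so that $\sum\tilde m_j\leq C\|y\|_{\mathcal M}$.

Suppose that exactly $l$ of the $x_i$ lie in $[j,j+1)$. The corresponding integrals have sum at most $\tilde m_j$, so the product of their squares is at most $(\tilde m_j/l)^{2l}\leq\tilde m_j^{2l}/l!^2$. Therefore
\[
\log D_v(-\tau)\leq\sum_j\log\sum_{l\geq0}\frac{(\tau\tilde m_j^2)^l}{l!^3}\leq\sum_j\min\big\{\tau\tilde m_j^2,\ 3(\tau\tilde m_j^2)^{1/3}\big\}.
\]
Taking $v=u_0\in Y_+$ and using \eqref{sq}, we get $\sum\sqrt{c_k}\leq C\|y_0\|_{\mathcal M}$. The series of peakons thus converges in $H^1$, uniformly in $t$, and Theorem \ref{T2}(3) gives the stated limit.

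For the lower bound, keep only the configurations whose points lie in distinct intervals $[j-1,j)$, with $j$ of a fixed parity. This gives $D_v(-\tau)\geq\prod_j(1+\frac12e^{-4}\tau m_j^2)$, the product running over those $j$. Take $v=u(t)$. By \eqref{EL}, $D_v(-\tau)\leq D(-\tau)$. Applying \eqref{sq} for both parities yields $\|y(t)\|_{\mathcal M}\leq C\sum\sqrt{c_k}$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{volt}}\label{a1}
For $h\geq0$ we have
\[
Th\leq2a^2\int_{-\infty}^\xi b^2h+2b^2\int_{-\infty}^\xi a^2h.
\]
Moreover $\int b^2\omega=\|w\|^2+\|G\|_\HS^2$ and $\int_{-\infty}^\xi a^2\omega\leq(1+\|w\|^2)\alpha$. So $T\omega\leq C\omega$, and every partial sum $h$ of the series belongs to $\mathcal W$. Such a sum satisfies $h\leq\omega+\rho Th\leq a^2\phi+b^2\psi$, where
\[
\phi=1+2\rho\int_{-\infty}^\xi b^2h,\qquad\psi=\alpha+2\rho\int_{-\infty}^\xi a^2h.
\]
Then $\psi'\leq(1+2\rho)a^4\phi+2\rho w^2\psi$. Since $\phi$ is non-decreasing, Gronwall's lemma gives $\psi\leq C\alpha\phi$. Consequently
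\[
\phi'\leq2\rho(w^2\phi+b^4\psi)\leq C(w^2+\alpha b^4)\phi,
\]
and so $\phi\leq C$. Hence $h\leq C\omega$. The constants depend only on $\rho$ and on bounds for $\|w\|$ and $\|G\|_\HS$, which are uniform by Proposition \ref{lax}. The estimate for $T^*$ is symmetric. \qed

\subsection{Proof of Lemma \ref{type}}\label{a2}
Assume $v\neq0$, and write $\|h\|_*^2=\sum_j\|h\|_{L^4(j,j+1)}^2$. Then $\|w_v\|_*<\infty$. Given $\delta>0$, choose $h=e^x\theta_0$ with $\|w_v-h\|_*\leq\delta$, where $\theta_0$ is a compactly supported step function. Let $K$ be its number of jumps. Choose $\mu\in(0,1)$ with $\mu\|h\|_*\leq\delta$, and put $W=|w_v-h|+\mu|h|$. Thus $\|W\|_*\leq2\delta$ and $|w_v|\leq W/\mu$.

The weight $\rho(x)=\sum_je^{-|x-j|}\|W\|_{L^4(j,j+1)}^2$ satisfies $\rho(x')\leq e^{|x-x'|}\rho(x)$, and
\[
\int\Psi\leq6\|W\|_*^2,\qquad\hbox{where }\ \Psi=W^2+\rho+W^4/\rho.
\]
If $\theta_0$ has no jump between $x_i$ and $x_{i+1}$, then $h$ cancels in the $i$-th factor of \eqref{Mv}, and
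\[
\big(w_v(x_i)-e^{x_i-x_{i+1}}w_v(x_{i+1})\big)^2\leq2W(x_i)^2+2\rho(x_i)\frac{W(x_{i+1})^2}{\rho(x_{i+1})}.
\]
For the at most $K$ other values of $i<n$, the same bound holds with an extra factor $\mu^{-2}$. The last factor of \eqref{Mv} is at most $\mu^{-2}W(x_n)^2$.

Expand the product. In each of the $2^{n-1}$ terms, every variable carries one of the weights $W^2$, $\rho$ or $W^4/\rho$. Therefore
\[
M_n(v)\leq\mu^{-2K-2}\,\frac{4^n}{n!}\Big(\int\Psi\Big)^n\leq\mu^{-2K-2}\,\frac{(96\delta^2)^n}{n!}.
\]
Since $\delta$ is arbitrary, the lemma follows. \qed

\subsection{Proof of Lemma \ref{osc}}\label{a3}
Here $\theta=e^{-x}w_{u_0}$ is non-negative and non-increasing. Hence $\mathcal A_{u_0}(x,x')=e^{x+x'}k(\theta(x),\theta(x'))$, where
\[
k(\mu,\mu')=\mu'^2-(\mu'-\mu)_+^2=2\int_0^\infty\!\!\int_0^\infty\one_{z<\mu}\one_{z<z'}\one_{z'<\mu'}\,dz\,dz'.
\]
Let $\nu$ be the restriction to $(0,\infty)$ of the image of $e^{2x}dx$ under $\theta$. Through the isometry $h\mapsto e^xh(\theta)$, the non-zero eigenvalues of $\mathcal A_{u_0}$ are those of $k$ on $L^2(\nu)$, with the same multiplicities. The set $\supp\nu$ is finite exactly when $\supp y_0$ is, and then they have the same cardinality.

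Let $n$ be an integer not exceeding this cardinality. The exterior power $\Lambda^nk$ acts on functions of increasing $n$-tuples, with the continuous kernel $\det(k(\mu_i,\mu'_j))$. By the Cauchy-Binet formula, this kernel is $2^n$ times the volume of
\[
\{(z,z'):\ \mu_{i-1}<z_i<\mu_i,\ \ z'_{i-1}<z_i<z'_i,\ \ \mu'_{i-1}<z'_i<\mu'_i\ \hbox{ for all }i\},
\]
where $\mu_0=\mu_0'=z_0'=0$. It is non-negative. It is positive when $\max(\mu_{i-1},\mu'_{i-1})<\min(\mu_i,\mu'_i)$ for all $i$, and in particular when the two tuples differ in at most one entry.

Any two increasing tuples in $\supp\nu$ are joined by $2n$ such changes: lower the entries of each, from the first to the last, to the entrywise minimum. So $(\Lambda^nk)^{2n}$ has a strictly positive kernel. We now apply Jentzsch's theorem \cite[Chapter V]{Sch}: a compact operator on $L^2$ with a non-negative kernel, some iterate of which is strictly positive, has a positive and algebraically simple eigenvalue exceeding all the others in modulus. With the $\lambda_j$ ordered by decreasing modulus, this says that $\lambda_1\cdots\lambda_n>0$ and $|\lambda_n|>|\lambda_{n+1}|$, where $\lambda_{n+1}=0$ if there is no further eigenvalue. The lemma follows by induction on $n$. \qed

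\end{document}
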